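\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amsfonts,amssymb,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\reals}{\mathbb{R}}
\newcommand{\Len}{\mathscr{L}}
\newcommand{\cA}{\mathcal{A}}

\title[A delayed length estimate for curve shortening flow]{A delayed length estimate for curve shortening flow and arbitrary compact initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the level set flow of every compact connected set in the plane has smooth boundary at all positive times before its extinction. This removes the hypothesis of local connectivity from a theorem of Lauer. We then remove connectedness: for any compact $K$ and any $t>0$, the boundary of $K_t$ is, outside a finite set, a lamination by smooth closed curves. Compactness cannot be removed. The proofs rest on a new length estimate. If two smooth closed curves bound an annulus of area $\cA$, then after time $\cA/\pi$ the length and curvature of either one are controlled by the initial length of the other. The waiting time is sharp. This establishes, for closed curves, a form of the delayed regularity principle proposed by Sobnack and Topping.
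\end{abstract}

\maketitle

\section{Introduction}

A family of plane curves $\gamma_t$ evolves by curve shortening flow (CSF) if
$$
\frac{\partial\gamma}{\partial t}=\kappa\nu,
$$
where $\nu$ is a unit normal and $\kappa$ is the corresponding curvature. By the work of Gage and Hamilton~\cite{GH86} and Grayson~\cite{G87}, a smooth embedded closed curve stays smooth and embedded, loses enclosed area at the rate $2\pi$, and shrinks to a point when that area is used up. The level set flow~\cite{CGG91,ES91} extends CSF by assigning an evolution $K_t$ to every compact set $K$. It is natural to ask which sets are smoothed by it.

Ecker and Huisken~\cite{EH89,EH91} showed that locally Lipschitz graphs become smooth immediately. Lauer~\cite{L13} proved that if $K\subset\reals^2$ is compact, connected and locally connected, then $K_t$ instantly acquires a smooth boundary, unless it vanishes. His proof bounds the length of an evolving curve by the number of times the initial curve crosses a thin strip. Local connectivity is what keeps this number bounded along a sequence of approximations. Lam and Lauer~\cite{LL19} later treated a set which is not locally connected, the closed-up topologist's sine curve, using grim reapers adapted to its shape. In higher dimensions, Hershkovits~\cite{He17} proved smoothing for sufficiently flat Reifenberg sets.

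We show that in the plane no regularity of any kind is needed. Write $m$ for Lebesgue measure.

\begin{thm}\label{main}
Let $K\subset\reals^2$ be compact and connected. For every $t>0$ the set $K_t$ is empty, a point, a smooth closed curve, or a compact connected region bounded by finitely many disjoint smooth closed curves. Moreover, for all sufficiently small $t>0$:
\begin{enumerate}
\item if $m(K)=0$ and $\reals^2\setminus K$ is connected, then $K_t=\emptyset$;
\item if $m(K)=0$ and $\reals^2\setminus K$ has exactly two components, then $K_t$ is a smooth closed curve;
\item in all other cases $K_t$ has nonempty interior.
\end{enumerate}
\end{thm}

For example, a pseudo-circle of measure zero, which contains no arc at all, instantly becomes a smooth closed curve.

Without connectedness one cannot expect finitely many curves, as a Cantor set of concentric circles shows. The next theorem says that this example is typical.

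\begin{thm}\label{compact}
Let $K\subset\reals^2$ be compact and let $t>0$.
\begin{enumerate}
\item The components of $K_t$ are the nonempty sets $C_t$, where $C$ is a component of $K$. Only finitely many of them are points.
\item $\partial K_t$ is the union of these points and a family of disjoint smooth closed curves. Every sequence of curves in the family has a subsequence which either converges smoothly, with multiplicity one, to a curve of the family, or shrinks to one of the points.
\end{enumerate}
\end{thm}

Thus $\partial K_t$ is a smooth lamination away from a finite set. We also obtain a complete criterion for fattening in the plane.

\begin{cor}\label{trichotomy}
For a compact set $K\subset\reals^2$ exactly one of the following holds.
\begin{enumerate}
\item $K_t=\emptyset$ for all $t>0$.
\item $K_t$ is nonempty for small $t$, and for all $t>0$ it has empty interior and is a disjoint union of smooth closed curves and finitely many points.
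\item $K_t$ has nonempty interior for all small $t>0$.
\end{enumerate}
Case (1) occurs if and only if every component of $K$ has measure zero and connected complement. Case (3) occurs if and only if some component of $K$ has positive measure or at least three complementary components.
\end{cor}

The only hypothesis left is compactness. In $\S$\ref{examples} we give a closed connected set for which $\partial K_t$ fails to be a lamination at a dense set of times.

\subsection{Length estimates using area}

Sobnack and Topping~\cite{ST24} proposed the following principle, for both compact and noncompact curves: if two disjoint solutions of CSF bound a region of area $\cA$, then the regularity of one should control that of the other after time $\cA/\pi$. They proved it for a graph over a static line, and showed that no estimate holds earlier. In~\cite{ST26} they treated nongraphical curves with radial ends, with a waiting time given by the swept area. Our main estimate is a version of their principle for arbitrary embedded closed curves.

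\begin{thm}\label{delayed}
For all $L,\epsilon>0$ and $j\geq0$ there is a constant $C=C(L,\epsilon,j)$ with the following property. Let $\sigma$ and $\gamma$ be disjoint smooth embedded closed curves which bound an annulus of area $\cA$, and suppose that $\sigma$ has length $\Len(\sigma)\leq L$. Let $T$ be the extinction time of the inner curve. If
$$
\frac{\cA}{\pi}+\epsilon\leq t\leq T-\epsilon,
$$
then $\Len(\gamma_t)+\sup_{\gamma_t}|\partial_s^j\kappa|\leq C$, and $\gamma_t$ has an embedded tubular neighbourhood of width $1/C$.
\end{thm}

Either curve may be the inner one, and nothing is assumed about the shape of $\gamma$. The time $\cA/\pi$ cannot be lowered (Proposition~\ref{sharp}). Nor would it be enough to control $\sigma$ at time $t$ alone (Remark~\ref{sametime}).

It is essential that the waiting time does not depend on $\sigma$. Far out in an exhaustion of a bounded simply connected domain by smooth disks, the area between any two of the boundary curves is small. One of these curves therefore controls all later ones after a short time, however complicated it may be. This is how Theorem~\ref{main} is proved.

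The constants in Theorem~\ref{delayed} come from a compactness argument, but the underlying length estimate, Theorem~\ref{length}, is explicit.

\subsection{Outline of the proof of Theorem~\ref{delayed}}

Suppose that $\gamma$ surrounds $\sigma$. A short cut across the region inside $\gamma$ can remove little more than the area $\cA$, since it cannot remove much of the region inside $\sigma$. What it removes is a union of fingers. The boundary of a finger turns through an angle of about $\pi$, so each finger loses area at about that rate. After time $\cA/\pi$ there should be none left.

To make this precise we use the isoperimetric profile $I(a,t)$ of the region inside $\gamma_t$. In the relevant range it satisfies
\begin{equation}\label{intro_ineq}
I_t\geq \pi I_a+I^2I_{aa}
\end{equation}
in the viscosity sense. The use of isoperimetric quantities in CSF is due to Hamilton~\cite{H95}, and comparison for the whole profile is due to Andrews and Bryan~\cite{AB11}. The variational computation behind \eqref{intro_ineq} is essentially theirs. Their comparison starts from a lower bound for $I$ at all small areas, whereas here nothing is known for $a\leq\cA$. We use a barrier which vanishes on an interval and is carried towards $a=0$ by the first order term in \eqref{intro_ineq}. This requires us to allow minimizers with many components.

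A second, self-similar barrier then improves the bound near $a=0$ until it controls the radius of inscribed disks, and hence the length. Higher regularity follows from the length bound.

\subsection{Outline of sections}

In $\S$\ref{profile} we derive the differential inequality, and in $\S$\ref{barriers} we construct the two barriers. The length estimate is proved in $\S$\ref{length_section} and Theorem~\ref{delayed} in $\S$\ref{compactness_section}. In $\S$\ref{lsf} we recall what we need about the level set flow. Theorem~\ref{main} is proved in $\S$\ref{smooth}, and Theorem~\ref{compact} in $\S$\ref{disconnected}. The examples are in $\S$\ref{examples}.

\section{The isoperimetric profile}\label{profile}

From now on a \emph{curve} is smooth, embedded and closed unless we say otherwise. We write $\Omega_t$ for the open region enclosed by $\gamma_t$, and $\Omega=\Omega_0$.

Let $U\subset\reals^2$ be a bounded connected open set with smooth boundary, and let $P(S;U)$ be the perimeter of $S$ relative to $U$. The \emph{isoperimetric profile} of $U$ is
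$$
I_U(a)=\inf\{P(S;U)\mid S\subset U,\ m(S)=a\},\qquad 0<a<m(U).
$$
We use the following standard facts. For the regularity in (I2) see~\cite{GMT83,Gr87}.

\begin{itemize}
\item[(I1)] $I_U$ is positive and $I_U(a)=I_U(m(U)-a)$. If $U_t$ varies smoothly, then $I_{U_t}(a)$ is continuous in $(a,t)$.
\item[(I2)] The infimum is attained by an open set $S$ for which $\Sigma=\overline{\partial S\cap U}$ is a finite disjoint union of circles in $U$ and of circular arcs or segments. The arcs meet $\partial U$ only at their endpoints, and do so orthogonally. All components of $\Sigma$ have the same curvature $k$, taken positive when $S$ is locally convex along $\Sigma$.
\item[(I3)] There is $h(U)>0$ such that $P(S;U)\geq h(U)\min\{m(S),m(U\setminus S)\}$ for all $S\subset U$.
\end{itemize}

We need to work both inside and outside a curve. It is convenient to truncate the outside.

\begin{defn}
A \emph{side} of $\gamma$ is either the disk $U=\Omega$, or an annulus $U=B_{10d}\setminus\overline\Omega$, where $B_d$ is a round disk of radius $d$ containing $\gamma$ and $B_{10d}$ is concentric with it. We write $U_t$ for the domain obtained by evolving all of $\partial U$ by CSF, for as long as $\gamma_t$ exists.
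\end{defn}

In the first case $m(U_t)=m(U)-2\pi t$. In the second case $m(U_t)=m(U)\geq99\pi d^2$, the curve $\gamma_t$ stays in $B_d$, and the outer circle has radius greater than $9d$, because $t<d^2/2$.

Fix a side $U$ and put $I(a,t)=I_{U_t}(a)$.

\begin{defn}
An area $a$ is \emph{admissible} at time $t$ if
\begin{enumerate}
\item $a\leq m(U_t)/3$,
\item $I(a,t)^2\leq m(\Omega_t)$, and
\item $I(a',t)\geq I(a,t)$ whenever $a\leq a'\leq m(U_t)/2$.
\end{enumerate}
\end{defn}

\begin{lem}\label{topology}
Let $a$ be admissible at time $t$, and let $S\subset U_t$ be a minimizer of area $a$ with $k>0$. If $N$ is the number of components of $\Sigma$ which are arcs, then $2\chi(S)-N\geq1$.
\end{lem}

\begin{proof}
We first show that $W=U_t\setminus\overline S$ is connected. If it is not, add to $S$ a component of $W$ of least area. This strictly lowers the perimeter. By (1), the new area $a'$ satisfies
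$$
a<a'\leq a+\tfrac12(m(U_t)-a)\leq m(U_t)-a.
$$
But then (3) and the symmetry of the profile give $I(a',t)\geq I(a,t)$, a contradiction.

Next we claim that each component of $\Sigma$ separates $U_t$ into two parts, and that the part on the side of $S$ is a topological disk. By (2) and the isoperimetric inequality, a circle in $\Sigma$ cannot surround $\gamma_t$. So it bounds a round disk in $U_t$, which is on the side of $S$ because $k>0$. For an arc the claim is clear if $U_t$ is a disk.

Suppose that $U_t$ is an annulus. By (2) the arc has length less than $2d$. Its ends therefore lie on the same boundary curve, and it cuts off a topological disk $\Delta$ which is either contained in $B_{2d}$ or disjoint from $B_{8d}$. Hence $m(\Delta)\leq36\pi d^2<m(W)$. The connected set $W$ must then lie in the other part, and the claim follows.

Since $W$ is connected, none of these disks meets $W$. So they are exactly the components of $S$. A component bounded by a circle contributes $2$ to $2\chi(S)-N$, and one cut off by an arc contributes $1$.
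\end{proof}

It is easiest to work with $F=\frac12I^2$. Define
$$
Q[u]=2uu_{aa}+u_a(\pi-u_a).
$$

\begin{prop}\label{viscosity}
Let $t_0>0$ and let $u$ be smooth near $(a_0,t_0)$. Suppose that $u\leq F$ at all nearby points with $t\leq t_0$, with equality at $(a_0,t_0)$. Suppose also that either $u_a(a_0,t_0)=0$, or $u_a(a_0,t_0)>0$ and $a_0$ is admissible at time $t_0$. Then $u_t\geq Q[u]$ at $(a_0,t_0)$.
\end{prop}

\begin{proof}
Put $\phi=\sqrt{2u}$. Let $S\subset U_{t_0}$ be a minimizer of area $a_0$, with perimeter $P=\phi(a_0,t_0)$. Let $n$ be the outer unit normal of $S$ along $\Sigma$. Let $\nu$ be the inner unit normal of $\partial U_{t_0}$ and $\kappa$ the corresponding curvature, and let $\kappa_\Sigma$ be the sum of the values of $\kappa$ at the endpoints of $\Sigma$.

First deform $S$ within $U_{t_0}$ by a vector field which is tangent to $\partial U_{t_0}$ and equals $n$ on $\Sigma$. Call the resulting sets $S^\lambda$. At $\lambda=0$ the area has derivative $P$ and the perimeter has derivative $kP$. The second variation formula for a normal speed $f$ (see~\cite{SZ98}) is
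$$
\frac{d^2}{d\lambda^2}\Big(P(S^\lambda;U_{t_0})-k\,m(S^\lambda)\Big)
=\int_\Sigma(f_s^2-k^2f^2)\,ds-\sum_{\partial\Sigma}\kappa f^2,
$$
and here $f=1$. The function $P(S^\lambda;U_{t_0})-\phi(m(S^\lambda),t_0)$ has a local minimum at $\lambda=0$. Therefore $k=\phi_a$ and
\begin{equation}\label{second}
-k^2P-\kappa_\Sigma\geq P^2\phi_{aa}.
\end{equation}

Next carry $S$ to sets $S_t\subset U_t$ by a smooth family of diffeomorphisms $\overline{U}_{t_0}\to\overline{U}_t$, equal to the identity at $t_0$, whose velocity on the boundary is $\kappa\nu$. Let $f$ now be the $n$-component of this velocity along $\Sigma$. At $t=t_0$,
$$
\frac{d}{dt}P(S_t;U_t)=k\int_\Sigma f\,ds-\kappa_\Sigma,\qquad
\frac{d}{dt}m(S_t)=\int_\Sigma f\,ds-\int_{\partial S\cap\partial U_{t_0}}\kappa\,ds.
$$
The set $S$ has $2N$ right-angled corners. By the Gauss--Bonnet theorem the last integral equals $\pi\mu-kP$, where $\mu=2\chi(S)-N$.

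The function $P(S_t;U_t)-\phi(m(S_t),t)$ is nonnegative just before $t_0$ and vanishes at $t_0$, so its derivative there is nonpositive. Together with \eqref{second} this gives
$$
\phi_t\geq-\kappa_\Sigma-k^2P+\pi\mu k\geq\phi^2\phi_{aa}+\pi\mu\phi_a.
$$
Either $\phi_a=0$, or $\phi_a>0$ and $\mu\geq1$ by Lemma~\ref{topology}. In both cases $\phi_t\geq\phi^2\phi_{aa}+\pi\phi_a$. Multiplying by $\phi$ gives $u_t\geq Q[u]$.
\end{proof}

\section{Two barriers}\label{barriers}

Throughout this section $U$ is a side of $\gamma$, and $\Lambda,\delta>0$ are such that
\begin{equation}\label{hyp}
I_U(a)\geq\delta\qquad\text{for }\Lambda\leq a\leq m(U)/2.
\end{equation}
We fix a time $t>0$ for which
\begin{equation}\label{bdef}
b=\min\left\{\pi t-\Lambda,\ \ \delta\sqrt t,\ \ \frac{m(U)}3-\Lambda,\ \ \frac{m(\Omega)-2\pi t}{3}\right\}
\end{equation}
is positive, and we use $\tau$ for the time variable. Set
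$$
p=\frac{b}{3t},\qquad \omega=\frac{b}{2\pi},\qquad \beta=\frac{4\pi}{p}.
$$
Then $p<\pi/3$, $\beta>12$ and $\omega<t$. Also, for $0\leq\tau\leq t$,
\begin{equation}\label{small}
pb\leq m(\Omega_\tau)\qquad\text{and}\qquad b\leq m(U_\tau)/3.
\end{equation}

The first barrier removes the fingers.

\begin{lem}\label{first}
If $t-\omega\leq t_1\leq t$ and $0<a\leq m(U_{t_1})/2$, then
$$
F(a,t_1)\geq\frac p4\min\left\{a,\frac b2\right\}.
$$
\end{lem}

\begin{proof}
Let $c=\Lambda/t_1$. Since
$$
(\pi-p)t_1\geq\pi t-\pi\omega-pt=\pi t-\tfrac56b>\Lambda,
$$
we have $c<\pi-p$. Put
$$
q=\frac1{6t},\qquad g(\tau)=pe^{-3q\tau},\qquad x=a-\Lambda+c\tau.
$$
For $0\leq\tau\leq t$ we have $p/2\leq g\leq p$ and $b/2\leq g/2q\leq b$. Define $v=gx-qx^2$ and
$$
u=\begin{cases} v,&0\leq x\leq g/2q,\\ g^2/4q,& x\geq g/2q.\end{cases}
$$
Then $u$ is nondecreasing in $a$, and $v\leq u\leq pb/2\leq\delta^2/6$. A direct calculation gives $Q[v]=(\pi-g)v_a-2qgx$. Hence
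\begin{equation}\label{sub1}
v_\tau-Q[v]=(c+g-\pi)v_a-qgx<0\qquad\text{for }0<x\leq g/2q.
\end{equation}
We also have
\begin{equation}\label{third}
\Lambda-c\tau+b\leq m(U_\tau)/3\qquad\text{for }0\leq\tau\leq t_1,
\end{equation}
because both sides are affine in $\tau$ and the inequality holds at the endpoints. In particular $u$ is independent of $a$ for $a\geq m(U_\tau)/3$.

We claim that $F>u$ on the region
$$
0\leq\tau<t_1,\qquad \Lambda-c\tau\leq a\leq m(U_\tau)/2.
$$
This holds for $\tau=0$ by \eqref{hyp}, and for $x=0$ because $F>0$. Note that $\Lambda-c\tau$ is bounded away from zero on compact subintervals of $[0,t_1)$. So if the claim fails, there is a first time $\tau_*>0$ at which $F=u$ at some point $a_*$, and $x>0$ there.

Suppose that $x>g/2q$ at this point. Then $u$ is locally a function of $\tau$ alone, with $u_\tau<0$. It touches $F$ from below as in Proposition~\ref{viscosity}; if $a_*=m(U_{\tau_*})/2$, this uses the symmetry of the profile. The proposition gives $u_\tau\geq0$, a contradiction.

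Suppose instead that $x\leq g/2q$. Then $v$ touches $F$ from below, and $v_a\geq0$. The area $a_*$ is admissible: (1) follows from \eqref{third}, (2) from $2u\leq pb$ and \eqref{small}, and (3) from the monotonicity of $u$. Now Proposition~\ref{viscosity} contradicts \eqref{sub1}. This proves the claim.

Let $\tau\to t_1$. At time $t_1$ we have $x=a$, and $u\geq ga/2\geq pa/4$ for $a\leq b/2$. Since $u$ is nondecreasing, the lemma follows.
\end{proof}

For a half-plane one has $F=\pi a$. The second barrier recovers this value as $a\to0$, with a controlled error. Define
$$
w(a,\tau)=\frac{\pi a}{1+\beta\sqrt{a/\tau}}.
$$

\begin{lem}\label{secondbarrier}
If $0<a\leq m(U_t)/2$, then $F(a,t)\geq w(\min\{a,\omega\},\omega)$.
\end{lem}

\begin{proof}
With $y=\beta\sqrt{a/\tau}$ we compute
$$
w_a=\frac{\pi(2+y)}{2(1+y)^2},\qquad
w_{aa}=-\frac{\pi y(3+y)}{4a(1+y)^3},\qquad
w_\tau=\frac{\pi y^3}{2\beta^2(1+y)^2}.
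$$
Thus $w$ is increasing in $a$, and
$$
Q[w]=\frac{\pi^2y^2(5+2y)}{4(1+y)^4}.
$$
For $0<a\leq\tau$ we have $y\leq\beta$, and so
\begin{equation}\label{sub2}
\frac{w_\tau}{Q[w]}=\frac{2y(1+y)^2}{\pi\beta^2(5+2y)}\leq\frac{y(1+y)}{\pi\beta^2}<1.
\end{equation}

Write $\widetilde F(a,\tau)=F(a,t-\omega+\tau)$ for $0<\tau\leq\omega$. Since $\omega\leq b/2$, Lemma~\ref{first} gives
\begin{equation}\label{outer}
\widetilde F(a,\tau)\geq\frac{p\tau}4>w(\tau,\tau)\qquad\text{for }\tau\leq a\leq m(U_{t-\omega+\tau})/2.
\end{equation}
Fix $0<\eta<\omega$, and compare $\widetilde F$ with $u(a,\tau)=w(a-\eta,\tau)$ on the triangle $\eta\leq a\leq\tau\leq\omega$. We have $\widetilde F>u$ when $a=\eta$, where $u=0$, and also when $a=\tau$, by \eqref{outer}.

A first point of contact would therefore have $\eta<a<\tau$. There $a\leq b$ and $2u\leq pb$, so conditions (1) and (2) of admissibility follow from \eqref{small}. Condition (3) follows from the monotonicity of $u$ and \eqref{outer}. Proposition~\ref{viscosity} would then contradict \eqref{sub2}. So $\widetilde F>u$ on the triangle.

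Letting $\eta\to0$ at $\tau=\omega$ proves the lemma for $a\leq\omega$. For $a\geq\omega$ it is contained in \eqref{outer}.
\end{proof}

\section{The length estimate}\label{length_section}

We now convert the bound on the profile into a bound on inscribed disks.

\begin{thm}\label{length}
Let $U$ be a side of $\gamma$ satisfying \eqref{hyp}, and let $t>0$ be such that the number $b$ in \eqref{bdef} is positive. Then every point of $\partial U_t$ lies on the boundary of an open disk in $U_t$ of radius
$$
r=\frac{b^{3/2}}{750\,t},
$$
and $\Len(\gamma_t)\leq 2m(U_t)/r$.
\end{thm}

\begin{proof}
Note that $r=p\sqrt b/250$.

\smallskip
{\bf Claim:} An open disk $D\subset U_t$ whose boundary meets $\partial U_t$ in two points has radius $\rho\geq r$.
\smallskip

Suppose that $\rho<r$. Then $\pi\rho^2/2<\omega$. If $U_t$ is an annulus, then also $\rho<d$, so the two points lie on the same boundary curve.

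Let the two points subtend the angle $2\theta\in(0,\pi]$ at the centre of $D$. Join them within $D$ by the circular arc orthogonal to $\partial D$. Let $P$ be its length, and let $A\leq\pi\rho^2/2$ be the area of the smaller piece into which it cuts $D$. For $\theta<\pi/2$,
$$
P=\rho(\pi-2\theta)\tan\theta,\qquad
A=\rho^2\left(\theta-\tan\theta+\left(\tfrac\pi2-\theta\right)\tan^2\theta\right).
$$
Both increase from $0$ with $\theta$, and $dA/dP=P/(\pi-2\theta)$. The arc is at most a semicircle, so $P\leq\pi\rho\sin\theta\leq\pi\rho\theta$. Hence
$$
\frac{dA}{dP}\geq\frac P\pi\left(1+\frac{2\theta}\pi\right)\geq\frac P\pi+\frac{2P^2}{\pi^3\rho}.
$$
Integrating, we obtain for all $\theta\leq\pi/2$
\begin{equation}\label{lens}
A\geq\frac{P^2}{2\pi}+\frac{2P^3}{3\pi^3\rho}.
\end{equation}
The smaller piece lies in the disk which has the two points as the ends of a diameter. So we also have $A\leq P^2$.

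The arc separates $U_t$ into two parts, each of area at least $A$. Since $A\leq\omega$, Lemma~\ref{secondbarrier} applied to the smaller part gives $P^2/2\geq w(A,\omega)$. Therefore
$$
A\leq\frac{P^2}{2\pi}\left(1+\beta\sqrt{A/\omega}\right)\leq\frac{P^2}{2\pi}+\frac{\beta P^3}{2\pi\sqrt\omega}.
$$
Comparing this with \eqref{lens} we find
$$
\rho\geq\frac{4\sqrt\omega}{3\pi^2\beta}=\frac{p\sqrt b}{3\pi^3\sqrt{2\pi}}>r,
$$
a contradiction. This proves the claim.

By the claim, every point of $U_t$ at distance less than $r$ from $\partial U_t$ has a unique nearest point in $\partial U_t$. For $z\in\partial U_t$, let $\ell$ be the supremum of those $\lambda$ for which $z$ is the unique nearest point to $z+\lambda\nu(z)$. By~\cite[Theorem~4.8(6)]{F59}, the point $z+\ell\nu(z)$ is not interior to the set of points having a unique nearest point. Hence $\ell\geq r$, which is the first assertion.

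It follows that $\kappa\leq1/r$, and that the open inner normal segments of length $r$ are disjoint. So
$$
m(U_t)\geq\int_{\partial U_t}\int_0^r(1-\kappa\lambda)\,d\lambda\,ds\geq\frac r2\Len(\gamma_t).\qedhere
$$
\end{proof}

A second curve is one way to verify the hypothesis \eqref{hyp}.

\begin{cor}\label{twocurves}
For every curve $\sigma$ and every $\epsilon>0$ there is a constant $C=C(\sigma,\epsilon)$ with the following property. If $\gamma$ and $\sigma$ bound an annulus of area $\cA$, and the inner curve has extinction time $T$, then $\Len(\gamma_t)\leq C$ for $\cA/\pi+\epsilon\leq t\leq T-\epsilon$.
\end{cor}

\begin{proof}
Fix a round disk $B_d$ containing $\sigma$, so that $T\leq d^2/2$. If $\gamma$ is the outer curve, let $U$ and $V$ be the disks bounded by $\gamma$ and $\sigma$. Otherwise let $U$ and $V$ be the annuli between $\partial B_{10d}$ and these two curves. In both cases $V\subset U$ and $m(U\setminus V)=\cA$. There are only two possibilities for $V$, so (I3) holds for $V$ with a constant $h=h(\sigma)>0$.

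Let $\Lambda=\cA+\epsilon$. We may assume that the range of times is nonempty, so that $\pi T\geq\cA+2\pi\epsilon$. In the first case $m(U)=2\pi T+\cA\geq3\cA+4\pi\epsilon$. In the second case $m(U)\geq99\pi d^2$. Either way, $m(U)/3-\Lambda\geq\epsilon$ and $m(U)\leq100\pi d^2$.

If $S\subset U$ and $\Lambda\leq m(S)\leq m(U)/2$, then both $S\cap V$ and $V\setminus S$ have area at least $\epsilon$. Hence
$$
P(S;U)\geq P(S\cap V;V)\geq h\epsilon,
$$
and \eqref{hyp} holds with $\delta=h\epsilon$. For $t$ in the given range we get $b\geq\min\{\epsilon,h\epsilon^{3/2}\}$. Since $t\leq d^2/2$, the result follows from Theorem~\ref{length}.
\end{proof}

\section{A compactness property}\label{compactness_section}

In this section we show that a length bound gives full regularity an instant later. The idea of passing from length to $\int\kappa^2\,ds$ is also used in~\cite[$\S$6, $\S$9]{L13}. We say that curves converge \emph{smoothly} if suitable parametrizations converge in $C^\infty$. When the limit is embedded, this means that the convergence has multiplicity one.

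\begin{prop}\label{compactness}
Let $\gamma^n$ be curves in a bounded region with $\Len(\gamma^n)\leq L$, whose enclosed areas converge to $2\pi T>0$. Then a subsequence of the flows $\gamma^n_t$ converges smoothly, on compact subintervals of $(0,T)$, to a solution of CSF consisting of embedded closed curves.
\end{prop}

\begin{proof}
Fix $0<\eta<T/2$ and write $E=\int\kappa^2\,ds$. Since $d\Len/dt=-E$, for each large $n$ there is a time in $[0,\eta]$ at which $E\leq L/\eta$. We have
$$
\frac{dE}{dt}=-2\|\kappa_s\|_2^2+\int\kappa^4\,ds,\qquad
\sup\kappa^2\leq\frac E\Len+2E^{1/2}\|\kappa_s\|_2,\qquad
\Len E\geq4\pi^2.
$$
These combine to give $dE/dt\leq-\|\kappa_s\|_2^2+2E^3$.

So on a further interval, whose length is at most $\eta/2$ and depends only on $L$ and $\eta$, both $E$ and the time integral of $\|\kappa_s\|_2^2$ are bounded independently of $n$. At some time in this interval $\sup|\kappa|$ is therefore bounded independently of $n$. Since $\kappa_t=\kappa_{ss}+\kappa^3$, such a bound persists for a definite time, and the usual interior estimates bound all derivatives of $\kappa$. After passing to a subsequence, the flows converge smoothly on some open interval $J\subset(0,2\eta)$ to a solution consisting of immersed closed curves.

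Fix $t_0\in J$, and let $f:\reals/\ell\mathbb Z\to\reals^2$ parametrize the limit at time $t_0$ by arclength. We show that $f$ is injective. Suppose that $f(x)=f(y)$ with $x\neq y$. The two branches are tangent, since otherwise $\gamma^n_{t_0}$ would not be embedded for large $n$. Near this point and this time they are graphical solutions of CSF. They are limits of disjoint graphs, so they are ordered. By the strong maximum principle they agree near $f(x)$ at time $t_0$.

Thus $f(x+s)=f(y\pm s)$ for small $s$. By the same argument, this identity persists as long as $x+s\neq y\pm s$. With the minus sign the two parameters eventually meet, and there $f'=-f'$, which is absurd. With the plus sign $f$ is a multiple cover, which is impossible because its turning number is $\pm1$.

The limit at time $t_0$ is therefore embedded, and it encloses the area $2\pi(T-t_0)$. By Grayson's theorem its evolution is smooth and embedded until time $T$. Smooth dependence on initial data gives convergence on compact subintervals of $[t_0,T)$. Now let $\eta\to0$ and take a diagonal subsequence.
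\end{proof}

\begin{proof}[Proof of Theorem~\ref{delayed}]
Let $\sigma^n,\gamma^n,\cA_n,T_n,t_n$ be any sequence satisfying the hypotheses, translated so that $\sigma^n$ passes through the origin. It suffices to show that a subsequence of $\gamma^n_{t_n}$ converges smoothly to an embedded curve. We may assume that $\gamma^n$ is always the inner curve or always the outer one. We may also assume that the areas enclosed by $\sigma^n$, which lie in $[4\pi\epsilon,L^2/4\pi]$, converge.

Let $\eta=\epsilon/8$. By Proposition~\ref{compactness} we may assume that $\sigma^n_\eta$ converges smoothly to an embedded curve. Push this limit slightly to the side away from $\gamma^n_\eta$. We obtain a fixed curve $\sigma'$ such that, for large $n$, the curves $\sigma'$ and $\gamma^n_\eta$ bound an annulus of area at most $\cA_n+\eta$, and the inner one has extinction time at least $T_n-2\eta$.

Apply Corollary~\ref{twocurves} to this pair, with $\epsilon/4$ in place of $\epsilon$, at time $t_n-\epsilon/2$. It shows that the curves $\gamma^n_{t_n-3\epsilon/8}$ have uniformly bounded length. They lie in a bounded region, because each is nested with the corresponding evolution of $\sigma^n$. They enclose areas of at least $2\pi\cdot11\epsilon/8$. Proposition~\ref{compactness}, applied to these curves at time $3\epsilon/8$, completes the proof.
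\end{proof}

\section{Level set flow in $\reals^2$}\label{lsf}

We use Ilmanen's formulation~\cite{I94}. A \emph{weak set flow} is a family of compact sets with closed space-time track which has the following avoidance property: if it is disjoint from a solution of CSF by closed curves at one time, then it stays disjoint from that solution. The \emph{level set flow} $K_t$ is the largest weak set flow with $K_0=K$. It has the following standard properties; see~\cite{ES91} and~\cite[$\S$10]{I94}.

\begin{itemize}
\item[(L1)] If $K\subset K'$, then $K_t\subset K'_t$.
\item[(L2)] If $K^n$ is a decreasing sequence of compact sets, then $(\bigcap K^n)_t=\bigcap K^n_t$.
\item[(L3)] If $K$ and $K'$ are disjoint, then $(K\cup K')_t$ is the disjoint union of $K_t$ and $K'_t$.
\end{itemize}

If $D$ is a smooth closed disk, then $D_t$ is the closed disk bounded by $(\partial D)_t$. It is a point at the extinction time and is empty afterwards.

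\begin{defn}
An \emph{open cell} is a bounded simply connected domain. A \emph{closed cell} is a nonempty compact connected set with connected complement.
\end{defn}

By the Riemann mapping theorem, an open cell $X$ is the union of a strictly increasing sequence of smooth closed disks $D^n$. Likewise a closed cell $X$ is the intersection of a strictly decreasing sequence of such disks. Here ``strictly'' means that the boundaries are disjoint. We define
$$
X_t=\bigcup_n D^n_t\qquad\text{or}\qquad X_t=\bigcap_n D^n_t,
$$
respectively. For a closed cell this is the level set flow, by (L2).

The avoidance principle shows that $X_t$ does not depend on the sequence, that $X\subset Y$ implies $X_t\subset Y_t$ for cells of either type, and that disjoint open cells have disjoint evolutions. Also $m(X_t)=\max\{m(X)-2\pi t,0\}$.

Let $K$ be compact and connected. We call the bounded components of $\reals^2\setminus K$ the \emph{holes} of $K$. They are open cells. The union $\widehat K$ of $K$ and its holes is a closed cell, the \emph{hull} of $K$. The following description does not require local connectivity.

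\begin{prop}[{\cite[Proposition 8.3]{L13}}]\label{description}
If $K$ is compact and connected, then $K_t=\widehat K_t\setminus\bigcup_\Gamma\Gamma_t$, where $\Gamma$ ranges over the holes of $K$.
\end{prop}

\section{Smoothness of the level set flow}\label{smooth}

\begin{thm}\label{cells}
Let $X$ be a cell and let $T=m(X)/2\pi$. For $0<t<T$ the set $X_t$ is an open or closed disk with smooth boundary, and the curves $\partial X_t$ evolve by CSF. For $t>T$ it is empty. If $X$ is open, then $X_T$ is empty. If $X$ is closed and $T>0$, then $X_T$ is a point.
\end{thm}

\begin{proof}
Let $D^n$ be the disks used to define $X_t$. Fix $0<t<T$ and put $\epsilon=\frac14\min\{t,T-t\}$. Choose $n_0$ with $|m(D^{n_0})-m(X)|<\epsilon$. For $n>n_0$ the curves $\partial D^{n_0}$ and $\partial D^n$ bound an annulus of area less than $\epsilon$, and both survive beyond time $T-\epsilon$. Corollary~\ref{twocurves}, with $\sigma=\partial D^{n_0}$, bounds $\Len(\partial D^n_t)$ independently of $n$.

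By Proposition~\ref{compactness}, a subsequence of the flows converges smoothly on $(t,T)$ to an embedded solution. For each $\tau\in(t,T)$ the disks $D^n_\tau$ are strictly nested. So their union, or intersection, is the open, or closed, disk bounded by the limit curve. Since $t$ was arbitrary, the first statement follows.

The statements about empty sets follow from the extinction times of the disks $D^n$. Finally, let $X$ be closed and $T>0$. Then $X_T$ is a nested intersection of nonempty compact sets, so it is nonempty. It lies in every open round disk which contains $X_t$ for some $t<T$. The curves $\partial X_t$ shrink to a point as $t\to T$, so $X_T$ is a point.
\end{proof}

We will use the following consequence of the strong maximum principle. If two cells are nested, or are open and disjoint, then at any positive time before either extinction their boundary curves are disjoint or equal.

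\begin{proof}[Proof of Theorem~\ref{main}]
Let $T=m(\widehat K)/2\pi$. By Proposition~\ref{description} and Theorem~\ref{cells}, $K_t$ is empty for $t>T$, and it is a point for $t=T>0$.

Let $0<t<T$. Then $\widehat K_t$ is a smooth closed disk. Only finitely many holes have $m(\Gamma)>2\pi t$, and the others have vanished. The surviving sets $\Gamma_t$ are disjoint smooth open disks in $\widehat K_t$. Two of them cannot have the same boundary, so their closures are disjoint. If one of them has the same boundary as $\widehat K_t$, then $K_t$ is that curve. Otherwise all the closures lie in the interior of $\widehat K_t$, and $K_t$ is a connected region with finitely many smooth boundary curves.

It remains to distinguish the three cases. In case (1) we have $T=0$. In the other cases $T>0$, and for $0<t<T$
$$
m(K_t)=m(K)-2\pi t+\sum_\Gamma\min\{m(\Gamma),2\pi t\}.
$$
In case (2) there is a single hole, of area $2\pi T$. So $m(K_t)=0$, and $K_t$ is a curve for all $0<t<T$. In case (3), either $m(K)>0$ or there are at least two holes. So $m(K_t)>0$ for small $t$, and $K_t$ is a region.
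\end{proof}

For disconnected sets we also need to know that the flow is continuous under nested limits.

\begin{prop}\label{continuity}
Let $X$ and $X^n$ be cells with $m(X^n)\to m(X)$. Suppose that $X^n\subset X$ for all $n$, or that $X\subset X^n$ for all $n$. Then $\partial X^n_t\to\partial X_t$ smoothly for $0<t<T=m(X)/2\pi$.
\end{prop}

\begin{proof}
Let $\eta=\frac14\min\{t,T-t\}$. For large $n$, the curves $\partial X^n_\eta$ and $\partial X_\eta$ are either equal or bound an annulus of area less than $\eta$. Corollary~\ref{twocurves}, with $\sigma=\partial X_\eta$ and $\epsilon=\eta$, bounds the lengths of the curves $\partial X^n_{3\eta}$. These curves are nested with $\partial X_{3\eta}$, so they lie in a bounded region.

By Proposition~\ref{compactness}, every subsequence of $\partial X^n_t$ has a further subsequence converging smoothly to an embedded curve. The closed disk bounded by this curve is nested with $\overline{X_t}$ and has the same area. So the curve is $\partial X_t$.
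\end{proof}

\section{Disconnected sets}\label{disconnected}

Let $K$ be compact, and let $C$ and $C'$ be distinct components of $K$. Then
\begin{equation}\label{nested}
\widehat C\cap\widehat{C'}=\emptyset,\quad\text{or one of the hulls lies in a hole of the other component.}
\end{equation}
Indeed, if $C'$ lies in a hole of $C$, then so does $\widehat{C'}$, because the hole is simply connected. If neither component lies in a hole of the other, then the connected set $\widehat C$ misses $C'$ and so lies in the unbounded component of $\reals^2\setminus C'$. Note that nested hulls of distinct components have different areas.

\begin{proof}[Proof of Theorem~\ref{compact}]
(1) A compact metric space has countably many sets which are both open and closed, and these sets separate its components. So there are finite partitions $\mathcal P_1,\mathcal P_2,\dots$ of $K$ into compact sets, each refining the one before, such that any two components are eventually separated. By (L3), for each $j$ the set $K_t$ is the disjoint union of the compact sets $Z_t$ with $Z\in\mathcal P_j$.

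Given $x\in K_t$, let $Z^j\in\mathcal P_j$ be the member with $x\in Z^j_t$. By (L1) the sets $Z^j$ decrease. Their intersection is a component $C$ of $K$, and $x\in C_t$ by (L2). Hence $K_t=\bigcup_C C_t$.

For $C\neq C'$, the sets $C_t$ and $C'_t$ lie in different members of one of these finite partitions of $K_t$. Each nonempty $C_t$ is connected by Theorem~\ref{main}, so these sets are the components of $K_t$.

The set $C_t$ is a point only if $m(\widehat C)=2\pi t$. By \eqref{nested} such hulls are pairwise disjoint. They lie in a bounded set, so there are finitely many.

\smallskip
(2) A disk contained in $K_t$ lies in a single component of $K_t$, so $\partial K_t=\bigcup_C\partial C_t$. Thus $\partial K_t$ consists of the point components together with the curves $\partial X_t$, where $X$ is the hull or a hole of a component of $K$ and $m(X)>2\pi t$. Any two of these curves are disjoint or equal.

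Let $X^n$ be a sequence of such cells, belonging to components $C^n$. Each component has only finitely many such cells, so we may assume that the $C^n$ are distinct. By \eqref{nested}, any two of the $X^n$ are disjoint or nested. Infinitely many of them cannot be pairwise disjoint, since each has area greater than $2\pi t$. By Ramsey's theorem we may therefore assume that the sequence is increasing or decreasing.

Suppose that it is increasing. Then there are holes $\Gamma^n$ of $C^n$ with
$$
X^{n-1}\subset\widehat{C^{n-1}}\subset\Gamma^n\subset X^n.
$$
So $X=\bigcup X^n=\bigcup\Gamma^n$ is an open cell. Its boundary is connected, and it lies in $K$ because each of its points is a limit of points of $\partial\Gamma^n\subset K$. Let $C$ be the component of $K$ containing $\partial X$. Since $C^n\subset X$, we have $C\neq C^n$. So $C$ misses $\partial\Gamma^n$, and hence misses $\Gamma^n$, for every $n$. Therefore $X$ is a hole of $C$. By Proposition~\ref{continuity}, $\partial X^n_t$ converges smoothly to the curve $\partial X_t$, which belongs to the family.

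Suppose that the sequence is decreasing. Then there are holes $\Gamma^n$ of $C^n$ with
$$
X^{n+1}\subset\widehat{C^{n+1}}\subset\Gamma^n\subset X^n.
$$
So $X=\bigcap X^n=\bigcap\widehat{C^n}$ is a closed cell. As before, $\partial X$ is connected and lies in a component $C$ of $K$. Since $X\subset\Gamma^n$, we have $C\neq C^n$, and hence $C\subset\Gamma^n$ for every $n$. Thus $\partial X\subset C\subset X$, which implies that $X=\widehat C$.

If $m(X)>2\pi t$, then Proposition~\ref{continuity} applies again. Otherwise $m(X)=2\pi t$, and $X_t=C_t$ is a point. By (L2) the compact sets $(\widehat{C^n})_t$, which contain the curves $\partial X^n_t$, decrease to this point.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{trichotomy}]
By Theorem~\ref{compact}, $K_t$ is empty if and only if every $C_t$ is empty, and $K_t$ has nonempty interior if and only if some $C_t$ does. Now apply Theorem~\ref{main} to each component. Its proof shows that a component in case (1) or (2) of that theorem is empty, a point or a curve at every positive time.
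\end{proof}

\section{Examples}\label{examples}

We first show that the waiting time in Theorem~\ref{delayed} is optimal. The example is a closed version of the thin spikes in~\cite{ST24}.

\begin{prop}\label{sharp}
Let $\cA>0$, and let $\sigma$ be a round circle with extinction time greater than $\cA/\pi$. There are curves $\gamma^\lambda$ surrounding $\sigma$, each bounding with $\sigma$ an annulus of area $\cA$, such that $\Len(\gamma^\lambda_t)\to\infty$ as $\lambda\to0$ for every $t<\cA/\pi$.
\end{prop}

\begin{proof}
Centre $\sigma$ at the origin. The rectangle $[0,\cA/\lambda]\times[-\lambda/2,\lambda/2]$ has area $\cA$ and overlaps the disk bounded by $\sigma$. So there is a curve $\gamma^\lambda$ which surrounds both and bounds with $\sigma$ an annulus of area exactly $\cA$.

Consider the part in $\{x\geq0\}$ of the grim reaper
$$
x=\frac{\cA-\pi t}{\lambda}+\frac\lambda\pi\log\cos\frac{\pi y}\lambda,\qquad|y|<\frac\lambda2.
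$$
At $t=0$ it lies in the rectangle. If $\lambda$ is small, then for $t<\cA/\pi$ its endpoints stay inside $\sigma_t$, and hence inside $\gamma^\lambda_t$. By the maximum principle the whole arc stays inside $\gamma^\lambda_t$. So $\gamma^\lambda_t$ surrounds both the origin and the point $((\cA-\pi t)/\lambda,0)$.
\end{proof}

\begin{rem}\label{sametime}
The principle in~\cite{ST24} is phrased informally in terms of the regularity of the second curve at the same time $t$. For closed curves one needs information from an earlier time. Take $\cA=2$ above, and let $\sigma^\lambda$ be a curve dividing the annulus into two annuli of area $1$. At $t=3/(2\pi)$ the curves $\sigma^\lambda_t$ are uniformly controlled, by Theorem~\ref{delayed} applied to $\sigma$ and $\sigma^\lambda$. The area between $\sigma^\lambda_t$ and $\gamma^\lambda_t$ is $1<\pi t$, and yet $\Len(\gamma^\lambda_t)\to\infty$.
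\end{rem}

Finally we turn to unbounded sets. The definition of the level set flow in $\S$\ref{lsf} extends to them on replacing compact sets by closed sets.

\begin{prop}
There is a closed connected set $K\subset\reals^2$ such that, for every rational $t>0$, the set $\partial K_t$ is not a lamination by smooth curves.
\end{prop}

\begin{proof}
Enumerate the positive rationals as $t_1,t_2,\dots$. For $j,n\geq1$, let $G^{j,n}(t)$ be the open convex region above a grim reaper of width $2^{-n-2}$ which moves upwards and has its tip at $(j+2^{-n},0)$ at time $t_j$. These regions lie in vertical strips with disjoint closures. Put
$$
M(t)=\reals^2\setminus\bigcup_{j,n}G^{j,n}(t),\qquad K=M(0).
$$
The set $K$ is closed. It is connected, because it contains every vertical line outside the open strips, and each strip can be crossed below its grim reaper.

We check that $K_t=M(t)$. A closed curve disjoint from $M(t)$ lies in a single region $G^{j,n}(t)$ and remains there. So $M(t)$ is a weak set flow.

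To see that it is the largest one, translate and rescale one of the regions to
$$
G(t)=\{|x|<\pi/2,\ \cos x>e^{t-y}\}.
$$
For $\alpha>1$ and $\alpha'>0$, the equation $\cos x=\alpha e^{t-y}+\alpha'e^{t+y}$, with $|x|<\pi/2$, defines an Angenent oval. This is a solution of CSF by closed curves, contained in $G(t)$. Given a point of $G(t)$, we can choose $\alpha$ and $\alpha'$ so that the equation holds at that point and the two terms on the right differ. The point then lies on an oval which has not yet become extinct, and which was disjoint from $K$ at time $0$. So no weak set flow starting from $K$ contains it.

At time $t_j$ the tips accumulate at $(j,0)\in\partial K_{t_j}$. Near this point, $\partial K_{t_j}$ consists of infinitely many disjoint arcs together with the half-line $\{j\}\times[0,\infty)$. No smooth curve in $\partial K_{t_j}$ passes through the endpoint of the half-line.
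\end{proof}

\end{document}
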